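\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sB}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Capa}{cap}

\title{Scaling limit of the random walk on the randomly oriented Manhattan lattice:
universality beyond $\mathcal H_{-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove a scaling limit for planar random walks in divergence-free random environments
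whose stream function grows like an additive Brownian motion. The main example is the
randomly oriented Manhattan lattice. The quenched law of $N^{-1}X(N^{3/2}\,\cdot)$
converges, jointly with the environment, to the law of a diffusion determined by two
independent Brownian motions. In particular $\bE|X(t)|^2\sim\sigma^2t^{4/3}$. The limit
does not depend on the symmetric part of the jump rates, which need be neither bounded nor
strongly elliptic. Uniqueness of the limit comes from the mutual singularity of the
energies dissipated by the walk and by its time reversal.
\end{abstract}

\section{Introduction}

Kozma and T\'oth \cite{KT} proved a central limit theorem for walks in doubly stochastic
environments whose drift is the curl of a stationary, square integrable stream tensor.
This hypothesis is the $\mathcal H_{-1}$ condition. T\'oth \cite{T26} has recently removed
strong ellipticity from that theorem. A standard example is the randomly oriented Manhattan
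lattice in dimension $d\ge4$. In the plane the stream function of this lattice grows like
the square root of the distance, so $\mathcal H_{-1}$ fails by a power. The mean square
displacement was predicted to grow like $t^{4/3}$ \cite{Re,LTV}.

This paper determines what replaces the central limit theorem in that case. The rescaled
walk converges to a diffusion in a white noise drift. The randomness of the environment
survives in the limit, and the conductances leave no trace. The proof has two components:
\begin{enumerate}[$\circ$]
\item An oscillation inequality, which says that the effective conductance at scale $R$ is
at least of order $R^{1/2}$. It leads to tightness.
\item A uniqueness theorem for the limiting resolvent equation, which has no second order
term.
\end{enumerate}
Both are deduced from one rigidity statement about the level lines of additive Brownian
motion.

\subsection{Preliminaries}

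An \emph{environment} is a family of rates $p(z,z')\ge0$, indexed by ordered pairs of
neighbours in $\ZZ^2$, such that $\sum_{z'}p(z,z')=\sum_{z'}p(z',z)$ for all $z$. Its
\emph{conductances} are $s(z,z')=\frac12(p(z,z')+p(z',z))$. Its \emph{stream function} is
the function $h$ on faces, unique up to an additive constant, for which
\[
p(z,z')-p(z',z)=dh(z,z'):=h(\text{face left of }(z,z'))-h(\text{face right of }(z,z')).
\]
Faces are identified with their centres. The walk $X$ has generator
$Lf(z)=\sum_{z'}p(z,z')(f(z')-f(z))$, and $\bP_z$ is its law in a fixed environment,
started at $z$. The annealed law of the walk started at $0$ is $\bP$. The \emph{reversed}
environment $p(z',z)$ has the same conductances and stream function $-h$. Its generator
$L^*$ is the adjoint of $L$ for counting measure.

A \emph{flow} is an antisymmetric function $j$ on oriented edges, and
$\Div j(z)=\sum_{z'}j(z,z')$. Every function $f$ defines a flow
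\begin{equation}\label{current}
j_f(z,z')=f(z)\,dh(z,z')+p(z,z')\big(f(z')-f(z)\big),\qquad \Div j_f=Lf .
\end{equation}

In the \emph{randomly oriented Manhattan lattice}, every row and every column of $\ZZ^2$
is given a direction by an independent fair coin. The walk crosses each edge at rate $1$
in the given direction, and never in the other. Thus $s\equiv\frac12$, and $h(x,y)$ is the
difference of two independent simple random walks, indexed by $y$ and by $x$. Its
continuum counterpart is
\[
H(x,y)=U(y)-V(x),
\]
where $U,V$ are independent two-sided standard Brownian motions.

Squares have sides parallel to the axes, and $Q(z,R)=z+[-R,R]^2$. For a square $S$, we
write $S^+$ and $S^*$ for the concentric squares with two and three times its side. A
\emph{cell} is a square with corners in $\ZZ^2$ whose side is a power of $2$. Finally,
$\osc_Df=\sup_Df-\inf_Df$.

\subsection{Conditions on the jump rates}

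An environment is \emph{$A$-admissible for $H$} in a square if, throughout that square,
\[
A^{-1}\le s\le A,\qquad |h-H|\le A .
\]
We assume that for every $M\ge2$ the random environment can be coupled with $H$ so that,
for all $a,q>0$,
\begin{equation}\label{cond}
\PP\big(p\text{ is not $M^a$-admissible for $H$ in }Q(0,M)\big)\le C_{a,q}M^{-q}.
\end{equation}

\subsection{The limit theorem}

For real $N\ge1$ put $X^N(t)=N^{-1}X(N^{3/2}t)$. Paths are compared in the Skorokhod
topology.

\begin{theorem}[Main theorem: scaling limit]\label{main}
There is a measurable family of laws $(\bP^H_x)_{x\in\RR^2}$ on continuous planar paths
$Z$, defined for almost every $H$, with the following properties.
\begin{enumerate}[(i)]
\item For almost every $H$, the process $Z$ is strong Markov and preserves Lebesgue
measure, and $\bP_x^H$ is weakly continuous in $x$. Averaged over $H$ and started at $0$,
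it is self-similar with index $2/3$. The law $\bP_0^H$ is not almost surely constant.
\item Assume \eqref{cond}, and let $h$ be interpolated continuously with $h(0)=0$. Then,
as $N\to\infty$,
\[
\big(N^{-1/2}h(N\,\cdot),\ \text{quenched law of }X^N\big)\Rightarrow\big(H,\ \bP^H_0\big).
\]
\item Assume \eqref{cond}. For every $q>0$,
\[
\lim_{t\to\infty}t^{-2q/3}\,\bE|X(t)|^q=\mathbb E\,\bE_0^H|Z(1)|^q\in(0,\infty).
\]
\end{enumerate}
\end{theorem}

Behind this is a statement in which the environments are deterministic.

\begin{theorem}[Universality]\label{univ}
There is $\kappa>0$ such that the following holds for almost every $H$. Let $N\to\infty$
along a sequence. Let $p_N$ be environments that are $N^{\kappa/2}$-admissible for
$N^{1/2}H(\cdot/N)$ in $Q(0,N^2)$, and let $z_N/N\to x$. Then the law of $X^N$, for the
walk in $p_N$ started at $z_N$ and stopped at the boundary of $Q(0,N^2)$, converges to
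$\bP_x^H$.
\end{theorem}

\noindent{\bf Remarks.}
(1) The convergence is along the full sequence, and the limit law is a function of $H$
alone.
\\
(2) We obtain no rate of convergence and no formula for the constants in (iii). Condition
\eqref{cond} asks much more of the conductances than the first moments that suffice in the
diffusive setting of \cite{T26}.

\subsection{Examples}

\subsubsection{The Manhattan lattice}
By \cite{KMT}, a simple random walk can be coupled with a Brownian motion so that their
maximal distance up to time $M$ exceeds $C\log M+y$ with probability at most $Ce^{-cy}$.
This gives \eqref{cond}. The case $q=2$ of Theorem \ref{main}(iii) is the planar conjecture
of \cite{LTV}, with an asymptotic constant.

\subsubsection{Adding conductances and a stationary stream term}
Add a stationary field $\tilde h$ to the Manhattan stream function, and let
$s=\frac12|dh|+\tilde s$ with $\tilde s>0$ stationary. If $\tilde h$, $\tilde s$ and
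$1/\tilde s$ have all moments, then \eqref{cond} follows by a union bound. No independence
is needed. All these walks have the same limit, with the same speed.

\subsection{Related earlier works}

The exponent $2/3$ was predicted by Redner \cite{Re}; see \cite{BG} for the physical
background and \cite{T18} for a survey. Ledger, T\'oth and Valk\'o \cite{LTV} bounded the
mean square displacement between $t^{5/4}$ and $t^{3/2}$, in the sense of Laplace
transforms. Bou-Rabee and Peres \cite{BP} recently proved that the planar walk is
transient. Nguyen \cite{Ng} found the three-dimensional growth rate up to iterated
logarithms. If only the rows are oriented, one coordinate is autonomous, and a functional
limit theorem is known \cite{GL}.

When $\mathcal H_{-1}$ fails logarithmically, the limit is still Brownian \cite{ABK24}; see
also \cite{CHT,CMOW}. For stream matrices with a small positive Hurst exponent, Armstrong,
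Bou-Rabee and Kuusi \cite{ABK26} proved power-law superdiffusion by a perturbative
renormalization argument. Our model has Hurst exponent $1/2$ and no small parameter.

We borrow several ideas. Induction on coarse-grained ellipticity is central to
\cite{ABK24,ABK26}. Lemma \ref{flat} is in the spirit of Aizenman and Burchard \cite{AB};
the lattice level lines themselves were analysed by Pete \cite{Pe}. The one-dimensional
count in Step 5 of Section \ref{s:rig} adapts an argument of Angel, Balka and Peres
\cite{ABP}. Uniqueness through a chain rule goes back to DiPerna and Lions \cite{DL}, and
its link with planar level sets to \cite{ABC}. Treating the failure of the chain rule as a
measure follows Duchon and Robert \cite{DR}.

\subsection{Blueprint of the proof and structure of the paper}

Formally the limiting generator is $\cL=U'(y)\partial_x+V'(x)\partial_y$. The solutions $u$
that arise from the walk are rough enough to violate the chain rule. The defect
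$\mu=\cL(u^2)-2u\cL u$ is a positive measure, the remnant of the Dirichlet form.

Section \ref{s:H} collects properties of $H$. Section \ref{s:rig} shows that a nonconstant
function of this roughness cannot have a small defect. The reason is that $H$ would be
almost constant along its level lines, and such lines are too long and too crowded.
Section \ref{s:bounds} applies this on the lattice and derives exit time bounds and a
Harnack inequality.

Section \ref{s:proof} compares a limit $u$ of forward solutions with a limit $u^*$ of
reversed solutions, possibly from another lattice model. Their defects have opposite signs.
If the defects were not mutually singular, then near some point a combination $u+au^*$
would have a negligible defect, contradicting rigidity. So they are singular. This yields
the product rule for $uu^*$, and hence uniqueness.

\medskip\noindent{\bf Constants.}
Three small exponents are fixed in this order: $\eta$ in Section \ref{s:H}; then
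$\eps\le1/100$, with $1/\eps$ an integer, in Section \ref{s:rig}; then $\kappa\le\eps^2$.
The symbol $C_B$ denotes a quantity $CB^{C'}$, which may change from line to line, with
$C'$ independent of $\kappa$. We take $\kappa C'\le\eps$ for each of the finitely many
exponents $C'$ that occur.

\section{The Brownian stream function}\label{s:H}

\subsection{Flat curves are long}

\begin{lemma}[One-dimensional estimates]\label{bm}
Let $W$ be a Brownian motion on an interval $I$ of length $\ell$, let $\rho\le\ell$, and let
$\lambda\ge1$. Outside an event of probability $C(\ell/\rho)^Ce^{-c\lambda}$:
\begin{enumerate}[(a)]
\item $W$ oscillates by at most $\lambda\rho^{1/2}$ on every subinterval of length $\rho$;
\item for every $a$, the set $\{x\in I:|W(x)-a|\le\rho^{1/2}\}$ is covered by
$\lambda(\ell/\rho)^{1/2}$ intervals of length $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is a Gaussian union bound. For (b), fix $a$ and count the successive visits to
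$[a-2\rho^{1/2},a+2\rho^{1/2}]$, waiting a time $\rho$ after each. Each visit contributes at
least $c\rho$ to the expected occupation time of this interval, and that expectation is at
most $C(\rho\ell)^{1/2}$ from any starting point. So the count has mean at most
$C(\ell/\rho)^{1/2}$. By the strong Markov property it has an exponential tail on that
scale. On the event (a) it suffices to consider $C\lambda\ell/\rho$ values of $a$.
\end{proof}

Call a curve \emph{flat} if $H$ oscillates by at most $1$ along it. Call a square of side
$\rho$ \emph{$g$-defective} if some flat curve starts in it, has endpoints at distance at
least $\rho$, and has length less than $g\rho$. Let $\pi(\rho,g)$ be the probability of
this event.

\begin{lemma}[Length of flat curves]\label{flat}
There are $\eta,c>0$ such that $\pi(\ell,\ell^{2\eta})\le\exp(-\ell^c)$ for all large $\ell$.
\end{lemma}

\begin{proof}
We first show that for $\rho\ge1$ and all large integers $M$,
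\begin{equation}\label{rec}
\pi(\rho,g)\le M^{-3}\quad\Longrightarrow\quad
\pi\big(M\rho,(1+M^{-0.1})g\big)\le e^{-M^c}.
\end{equation}
Let $S=[0,M\rho]^2$ and divide $S^*$ into $9M^2$ tiles of side $\rho$. Put
$\lambda=M^{0.01}$ and $\rho'=M^{0.95}\rho$. Outside an event of probability $e^{-M^c}$,
the following three statements hold.
\begin{enumerate}[1.]
\item \emph{All $g$-defective tiles lie in $CM^{0.1}$ rows and columns of tiles.} A curve may
be stopped at distance $\rho$ from its start. So tiles whose row indices and column indices
both differ by at least $3$ are independent. The probability that $k=\lceil M^{0.1}\rceil$
mutually separated tiles are defective is therefore at most $(9/M)^k$. Otherwise consider
a maximal separated family.
\item \emph{Lemma \ref{bm} holds for $U$ and $V$ on the projections of $S^*$}, with this
$\lambda$, at the scales $\rho$ and $\rho'$.
\item \emph{On every segment of length at least $M\rho/2$ with ends in
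$\rho\ZZ^2\cap S^*$, we have $\osc H>M^{0.011}\rho'^{1/2}$.} Cut the segment into
$m=\lfloor M^{0.01}\rfloor$ equal parts. The increments of $H$ over them are independent
Gaussians of variance at least $cM\rho/m$. Each is below the threshold with probability at
most $1/2$, and there are $CM^4$ segments.
\end{enumerate}
Take a flat curve from $z_0\in S$, stopped at distance $M\rho$ from $z_0$. As long as its
endpoint is at distance at least $\rho$ from $z_i$, let $z_{i+1}$ be its last point at
distance $\rho$ from $z_i$. This produces $z_0,\dots,z_n$, at mutual distances at least
$\rho$.

If $n<M+2M^{0.9}$, the polygon through these points stays within $C\rho'$ of the chord of
the curve. Then every point of the chord is within $C\rho'$ of some $z_i$. By 2, $H$
oscillates by at most $C\lambda\rho'^{1/2}$ on the chord, also after its ends are moved to
$\rho\ZZ^2$. This contradicts 3. Hence $n\ge M+2M^{0.9}$.

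In one row of tiles, $U$ varies by at most $\lambda\rho^{1/2}$. By flatness, the values of
$V$ at the $z_i$ in that row lie in an interval of length $(\lambda+1)\rho^{1/2}$. By 2,
the row contains at most $C\lambda^2M^{1/2}$ of the $z_i$. The same holds for columns. So
by 1 at most $M^{0.7}$ of the $z_i$ lie in defective tiles. For every other $i<n$, the arc
from $z_i$ to $z_{i+1}$ has length at least $g\rho$. This proves \eqref{rec}.

Choose $M_0$ such that \eqref{rec} holds and $e^{-M^c}\le M^{-6}$ for $M\ge M_0$. Write
$\ell=\rho M_0^n$ with $1\le\rho<M_0$, and choose $j$ with $n/4<2^{j+1}\le n/2$. Start from
$\pi(\rho,1)=0$. Apply \eqref{rec} $n-2^{j+1}+2$ times with $M=M_0$, and then once with
each of $M_0^2,M_0^4,\dots,M_0^{2^j}$. The resulting $g$ is at least
$(1+M_0^{-0.1})^{n/2}$, and the last value of $M$ is at least $M_0^{n/8}$.
\end{proof}

\subsection{Regular squares}

Let $B\ge1$. A square $Q$ of side $R$ is \emph{$B$-regular} if the following hold for all
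$0<\rho\le\ell\le R$, with $\lambda_\rho=B(R/\rho)^\kappa$. Here $W$ stands for each of $U$
and $V$ on the corresponding projection of $Q$.
\begin{enumerate}[(R1)]
\item $W$ oscillates by at most $\lambda_\rho\rho^{1/2}$ on every interval of length $\rho$.
\item For every interval $I$ of length $\ell$ and every $a$, the set
$\{x\in I:|W(x)-a|\le\rho^{1/2}\}$ is covered by $\lambda_\rho(\ell/\rho)^{1/2}$ intervals
of length $\rho$.
\item If $\ell/\rho\ge\lambda_\rho$, every curve in $Q$ with endpoints at distance at least
$\ell$, along which $\osc H\le\rho^{1/2}$, has length at least $\ell(\ell/\rho)^\eta$.
\end{enumerate}
This notion is invariant under Brownian scaling and under $H\mapsto-H$. It is also
\emph{hereditary}: a subsquare of side $R'$ is $B(R/R')^\kappa$-regular. Let $\sB(x,R)$ be
the least integer $B$ for which $Q(x,1000R)$ is $B$-regular.

\begin{lemma}[Most scales are regular]\label{scales}
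\begin{enumerate}[(i)]
\item $\PP(\sB(x,R)>B)\le C\exp(-B^c)$.
\item There is $B_0$ such that, almost surely, for every compact set, all large $n$ and
all $x$ in that set,
\[
\sB(x,2^{-n})\le n^C,\qquad \sB(0,2^n)\le n^C,\qquad
\#\{1\le k\le n:\sB(x,2^{-k})\le B_0\}\ge n/2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a square of side $R$ and put $\rho_j=2^{-j}R$. Say that a pair of functions
\emph{fails at level $j$} if it violates one of (R1)--(R3) for some
$\rho\in[\rho_j/2,\rho_j]$. Let $F_j$ be the event that some pair within uniform distance
$2\rho_j^{1/2}$ of $(U,V)$ fails at level $j$. Such a perturbation changes the tolerances
only by constant factors. Lemmas \ref{bm} and \ref{flat}, scaling, and a union bound over
positions and dyadic $\ell$ give
\begin{equation}\label{Fj}
\PP(F_j)\le C2^{Cj}\exp\big(-c(B2^{\kappa j})^c\big).
\end{equation}
Summing over $j$ proves (i). The first two bounds in (ii) follow from heredity and the
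Borel--Cantelli lemma.

For the last bound, fix $x$ and put $Q_k=Q(x,2^{-k})$. Let $\xi_k$ consist of the
increments of $U$ and $V$ on the parts of the projections of $Q_k$ that lie outside those
of $Q_{k+1}$. The $\xi_k$ are independent. For $i\ge i_0$, let $E(k,i)$ be the event that
one of the following occurs:
\begin{enumerate}[$\circ$]
\item some increment in $\xi_{k+i}$ exceeds $2^{i/4}2^{-(k+i)/2}$ in absolute value;
\item $i=i_0+2j$, and the pair obtained from $(U,V)$ by deleting the increments on the
projections of $Q_{k+i}$ is within $\rho_j^{1/2}$ of a pair that fails at level $j$ in
$Q_k$.
\end{enumerate}
This event depends only on $\xi_k,\dots,\xi_{k+i}$. If the first alternative occurs for no
$i\ge i_0$, then the oscillation deleted in the second is at most
$C2^{-k/2-i/4}\le\rho_j^{1/2}$, provided $i_0$ is large. Hence, if $Q_k$ is not
$B$-regular, some $E(k,i)$ occurs.

The deleted increments are independent of the others, and with probability at least $1/2$
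their oscillation is at most $\rho_j^{1/2}$. So the second alternative has probability at
most $2\PP(F_j)$. Taking $i_0$ large and then $B$ large, we get $\PP(E(k,i))\le e^{-100i}$.

Suppose that $n/3$ of the squares $Q_1,\dots,Q_n$ are not $B$-regular. Scanning $k$
upwards, we find disjoint intervals $[k_a,k_a+i_a]$ with $k_a\le n$ and
$\sum_ai_a\ge n/6$, such that all the $E(k_a,i_a)$ occur. By independence the probability
of this is at most
\[
e^{-50n/6}\Big(1+\sum_{i\ge1}e^{-50i}\Big)^n\le e^{-8n}.
\]
Take a union bound over the $C4^n$ points of $2^{-n}\ZZ^2$ near the compact set. Then use
the Borel--Cantelli lemma and heredity.
\end{proof}

\subsection{Integration against the stream function}

For a square $Q$ of side $R$, the notation $\sum_{|S|=\rho}$ refers to the squares of side
$\rho=2^{-j}R$ in its dyadic subdivision. On the lattice, $Q$ is a cell and $\rho\ge1$.

\begin{lemma}[Young-type bounds]\label{young}
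Let $g$ be a function on faces with modulus of continuity at most $\theta$.
\begin{enumerate}[(i)]
\item If $0\le f\le1$ and $\sigma$ is a horizontal lattice segment in $Q$ of length at most
a dyadic number $\rho_0\le R$, then
\[
\Big|\sum_{z\in\sigma}f(z)\,dg(z,z\pm e_2)\Big|\le C\theta(\rho_0)
+C\sum_{\rho\le\rho_0}\theta(\rho)\sum_{|S|=\rho,\ S\cap\sigma\ne\emptyset}\osc_Sf .
\]
The same holds for vertical segments, with $e_1$ in place of $e_2$.
\item If $F$ vanishes on $\partial Q$, then
\[
\Big|\sum_{z\in Q}F(z)\,dg(z,z+e_i)\Big|
\le C\sum_\rho\theta(\rho)\,\rho\sum_{|S|=\rho}\osc_SF .
\]
In the continuum the same bound holds for $|\int_QF\,\partial_ig|$, when $F$ is continuous
and $g$ is Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_\rho$ be constant on each half-open dyadic square of side $\rho$, and equal there to
the value of $f$ at the lower left corner. Write $f$ as its coarsest approximation plus the
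differences $f_{\rho/2}-f_\rho$. On a square $S$ of side $\rho$, this difference is
constant on each quarter and bounded by $\osc_Sf$. Sums of $dg$ telescope. They are at most
$\theta(\rho)$ along a segment of length at most $\rho$, and at most $\rho\theta(\rho)$
over a quarter of $S$. The same decomposition applied to $F$ gives (ii).
\end{proof}

The seminorm suited to our problem is
\[
[\Phi]_Q^2=\sup_\rho\ (\rho/R)^\eps\rho^{1/2}\sum_{|S|=\rho}(\osc_S\Phi)^2 .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\osc_Q\Phi\le R^{-1/4}[\Phi]_Q,\qquad
\sum_{|S|=\rho}\osc_S\Phi\le(R/\rho)^{5/4+\eps/2}R^{-1/4}[\Phi]_Q .
\end{equation}
Suppose that $\Phi$ is continuous with $[\Phi]_Q<\infty$, and that $\varphi$ is Lipschitz
and supported in $Q$. We define $\iint\Phi\varphi\,dx\,dU(y)$ and
$\iint\Phi\varphi\,dV(x)\,dy$ by mollifying $U$ and $V$ and passing to the limit. The
limits exist, and obey Lemma \ref{young}(ii), by (R1), \eqref{CS} and dominated
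convergence. This defines the distribution $\cL\Phi$:
\[
\langle\cL\Phi,\psi\rangle=-\iint\Phi\,\partial_x\psi\,dx\,dU(y)
-\iint\Phi\,\partial_y\psi\,dV(x)\,dy .
\]
Note that $\cL1=0$.

A smooth function $\psi$ is \emph{adapted} to $Q$ if it is supported in $Q$ and
$|\nabla^k\psi|\le R^{-k}$ for $k=0,1,2$. Given an environment, we call $Q$
\emph{$B$-good} if it is $B$-regular and the environment is $BR^\kappa$-admissible in it.
Goodness is hereditary in the same way as regularity.

\begin{lemma}[Flux bound]\label{flux}
Let $\psi$ be adapted to $Q$. If $Q$ is $B$-regular, then
$|\langle\cL\Phi,\psi\rangle|\le CBR^{1/4}[\Phi]_Q$. If $Q$ is a $B$-good cell and $\psi$
vanishes within distance $2$ of $\partial Q$, then
$|\sum_z\psi L\Phi|\le CBR^{1/4}[\Phi]_Q$.
\end{lemma}

\begin{proof}
Subtract a constant so that $\Phi$ vanishes somewhere in $Q$. Apply Lemma \ref{young}(ii)
to $F=\Phi\,\partial_i\psi$, with $\theta(\rho)=CB(R/\rho)^\kappa\rho^{1/2}$. By
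\eqref{CS}, scale $\rho$ contributes at most $CB(R/\rho)^{2\eps}\rho^{1/4}[\Phi]_Q$. On the
lattice, first sum by parts using \eqref{current}. The second term of $j_\Phi$ contributes
at most $CBR^{\kappa-1}\sum_{|S|=1}\osc_S\Phi$, which obeys the same bound.
\end{proof}

\section{Rigidity}\label{s:rig}

Fix a smooth nondecreasing function $\beta$, equal to $0$ on $(-\infty,\frac14]$ and to $1$
on $[\frac34,\infty)$. The \emph{contours} of a cell $S$ are the boundaries of the
concentric lattice squares between $S$ and $S^+$.

\begin{proposition}[Rigidity]\label{rig}
If $\eps$ is small enough, there is $K_0$ with the following property. Let $K\ge K_0$, with
$K^\eps$ a power of $2$, and put
\[
M=K^{40},\qquad\delta=M^{-3},\qquad\beta_t(\cdot)=\beta\big((\cdot-t)/\delta\big).
\]
Let $S$ be a cell of side $R\ge M^{10}$ such that $S^*$ is $K^{\eps^2}$-regular. Let $h$ be
a function on faces with $|h-H|\le R^\eps$ in $S^*$. Then no function $w$ on
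$S^+\cap\ZZ^2$ has all three of the following properties.
\begin{enumerate}[(a)]
\item $\osc w\ge1$ on at least half of the contours of $S$.
\item $[w]_{S^+}^2\le K^\eps R^{1/2}$.
\item For every $t$ with $[t,t+\delta]\subset[\min w,\max w]$, there are a flow $j_t$ and
numbers $\Delta_t(e)$ on the edges of $S^+$ such that
\begin{gather*}
|j_t(z,z')-\beta_t(w(z))\,dh(z,z')|\le\Delta_t(\{z,z'\}),\\
\sum_z|\Div j_t(z)|+{\sum_e}'\Delta_t(e)\le R^{1/2}/M,\qquad
\int\sum_e\Delta_t(e)\,dt\le R^{3/2}/M .
\end{gather*}
Here $z$ runs over the interior vertices of $S^+$, and $\sum'$ over the edges having an
endpoint at which $w\notin(t,t+\delta)$.
\end{enumerate}
\end{proposition}

\noindent{\bf Remark.}
Property (c) says that every $\beta_t(w)$ is almost transported by the flow. In other
words, $w$ dissipates almost no energy.

\begin{proof}
Suppose that such a $w$ exists. In expressions $K^{C\eps}$ the constant $C$ is absolute.
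By (b), the squares of the dyadic subdivision of $S^+$ satisfy
\begin{equation}\label{b}
\sum_{|S'|=\rho}(\osc_{S'}w)^2\le2K^\eps(R/\rho)^{1/2+\eps}.
\end{equation}
Both $H$ and $h$ have modulus of continuity at most $C\theta$ on scales $1\le\rho\le R$,
where $\theta(\rho)=K^\eps(R/\rho)^\eps\rho^{1/2}$. Put $r=R/K$ and $\rho_0=R/M$. We will
contradict \eqref{b} at $\rho=r$.

\medskip\noindent\emph{Step 1: a corridor.}
Let $d=RK^{-4\eps}$. The squares of side $d$ between $S$ and $\partial S^+$ form
$K^{4\eps}/2$ rings. By \eqref{b}, at most $CK^{3\eps+4\eps^2}$ of these squares have
$\osc w>0.01$. So by (a) some ring contains no such square, but contains two points at
which $w$ differs by at least $1$. Travel between them along at most three straight pieces
of the ring. We obtain a row or column $\cR$ of squares of side $d$, and a number $a$,
such that $w\le a$ on one end square and $w\ge a+0.3$ on the other. The roles of the two
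coordinates are symmetric. We therefore take $\cR$ to be a column, and call the two end
squares the bottom and the top respectively.

We use the following operation on a rectangular grid graph. Let $E$ be a set of vertices
that contains the top row and misses the bottom row. Let $T$ be the component of $E$
containing the top row. The \emph{filling} of $E$ is the complement of the component of
$T^c$ containing the bottom row. Filling is monotone in $E$. Each boundary edge of the
filling leads from a vertex of $E$ inside it to a vertex of $E^c$ outside it. The filling
and its complement are connected, so its boundary edges form a simple dual path from left
to right.

For $t\in[a+0.1,a+0.21]$, let $E_t$ be the filling of $\{w>t\}$ in $\cR$.

\medskip\noindent\emph{Step 2: $H$ is almost constant along $\partial E_t$.}
Let $\cG$ be the intersection of $\cR$ with an integer translate of $\rho_0\ZZ^2$. We view
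it as a grid graph whose edges $\sigma$ are segments of length $\rho_0$. Define
\[
Y_t(\sigma)=\sum_{\rho\le\rho_0}\theta(\rho)
\sum_{|S'|=\rho,\ S'\cap\sigma\ne\emptyset}\osc_{S'}\beta_t(w)
+\sum_{e\cap\sigma\ne\emptyset}\Delta_t(e).
\]
Suppose that each of $\sigma,\sigma'$ has one end in $E_{t+\delta}$ and the other outside
$E_t$. We claim that for $x\in\sigma$ and $x'\in\sigma'$,
\begin{equation}\label{cut}
|H(x)-H(x')|\le C\big(R^{1/2}/M+\theta(\rho_0)+Y_t(\sigma)+Y_t(\sigma')\big).
\end{equation}
We may assume that $\sigma$ and $\sigma'$ are disjoint. Since $E_{t+\delta}\subset E_t$,
the dual paths $\partial E_t$ and $\partial E_{t+\delta}$ can be drawn as disjoint simple
arcs $\Gamma_0$ and $\Gamma_1$. Each of $\sigma,\sigma'$ contains a subsegment from
$\Gamma_0$ to $\Gamma_1$ whose interior meets neither arc. These two subsegments and the
parts of $\Gamma_0,\Gamma_1$ between them form a Jordan curve. Push the subsegments
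slightly inwards, so that the curve avoids all vertices. By (c), the flux of $j_t$ through
the curve is at most $R^{1/2}/M$ in absolute value.

Every edge crossed by $\Gamma_0$ has an endpoint with $\beta_t(w)=0$ and $w\le t$. Every
edge crossed by $\Gamma_1$ has an endpoint with $\beta_t(w)=1$ and $w>t+\delta$. Hence, up
to an error $2R^{1/2}/M$, the flux through the first arc is $0$ and the flux through the
second is a telescoping sum of $dh$. That sum equals $\pm(H(x)-H(x'))$ up to
$C\theta(\rho_0)$. By Lemma \ref{young}(i), the flux through the subsegment of $\sigma$ is
at most $C(\theta(\rho_0)+Y_t(\sigma))$, and likewise for $\sigma'$. This proves
\eqref{cut}.

\medskip\noindent\emph{Step 3: a family of almost level curves.}
Choose the translate uniformly at random. A square of side $\rho\le\rho_0$ meets on average
at most $C\rho/\rho_0$ edges of $\cG$. Also
$\int\osc_{S'}\beta_t(w)\,dt\le\osc_{S'}w$. By \eqref{CS}, (b) and (c), the mean of
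$\int\sum_\sigma Y_t(\sigma)\,dt$ is at most
\[
C\sum_{\rho\le\rho_0}\theta(\rho)\frac\rho{\rho_0}K^{\eps}\Big(\frac R\rho\Big)^{5/4+\eps}
+CR^{1/2}\le CK^{2\eps}R^{1/2}M^{3/4+2\eps}\le\frac{R^{1/2}M^{0.8}}{100}.
\]
Fix a translate for which this bound holds. The set of $t$ with
$E_t\cap\cG\ne E_{t+\delta}\cap\cG$ has measure at most $CM^2\delta$. So there are levels
$t_1<\dots<t_K$ in $[a+0.1,a+0.2]$, spaced at least $1/(20K)$ apart, such that
\[
E_{t_j}\cap\cG=E_{t_j+\delta}\cap\cG,\qquad\sum_\sigma Y_{t_j}(\sigma)\le R^{1/2}M^{0.8}.
\]
Let $G_j$ be the filling of $E_{t_j}\cap\cG$ in the graph $\cG$. These sets decrease with
$j$. Let $\gamma_j$ be the dual path $\partial G_j$, drawn through the midpoints of the
edges it crosses and the centres of the faces of $\cG$.

The bound \eqref{cut} applies to any two edges crossed by $\gamma_j$. At most $M^{0.9}$ of
these edges have $Y_{t_j}>R^{1/2}M^{-0.1}$, and there are many more than $M^{0.9}$ in all.
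So every point of $\gamma_j$ is within $2RM^{-0.1}$ of a crossed edge with
$Y_{t_j}\le R^{1/2}M^{-0.1}$. Since $\theta(RM^{-0.1})=R^{1/2}K^{-2+5\eps}$, there are
numbers $h_j$ with
\begin{equation}\label{level}
|H-h_j|\le\zeta:=R^{1/2}/K\qquad\text{on }\gamma_j .
\end{equation}

\medskip\noindent\emph{Step 4: the heights $h_j$ vary little.}
All the $\gamma_j$ have the same horizontal projection $I$, of length at least $d/2$. Their
vertical projections $J_j$ are intervals whose two endpoints move monotonically with $j$.
By \eqref{level},
\[
\big|h_j-(\max_{J_j}U-\max_IV)\big|\le\zeta,\qquad\osc_{J_j}U\ge\osc_IV-2\zeta .
\]
Condition (R2), with $\ell=d/2$ and $\rho=\ell K^{-4\eps}$, gives $\osc_IV>\rho^{1/2}$.
Then (R1) gives $|J_j|\ge K^{-C\eps}R$. So the indices split into $K^{C\eps}$ consecutive
groups, in each of which the $J_j$ have a common point. Within a group, $\max_{J_j}U$ is
the larger of a nonincreasing sequence and a nondecreasing one. Its total variation there
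is thus at most $C\theta(R)$. Hence
\begin{equation}\label{bv}
\sum_j|h_{j+1}-h_j|\le K^{C\eps}R^{1/2}.
\end{equation}

\medskip\noindent\emph{Step 5: the curves are long, and they run together.}
Select rows and columns of $\cG$ at spacing $r$. They cut the rectangle spanned by $\cG$
into rectangles with sides at most $r$. Call the sides lying on the selected lines
\emph{long edges}. Let $n_j$ be the number of long edges crossed by $\gamma_j$.

The ends of $\gamma_j$ are joined by a chain of at most $n_j+1$ rectangles that it visits.
So they are joined by a polygon of length at most $Cr(n_j+1)$ that stays within $2r$ of
$\gamma_j$. Along this polygon $\osc H\le2\zeta+C\theta(r)\le R^{1/2}K^{-1/4}$. Condition
(R3), with $\ell=d/2$ and $\rho=RK^{-1/2}$, gives $n_j\ge K^{1+\eta/3-5\eps}$. Also
$n_j\le CK^2$. We may therefore keep $m\ge cK/\log K$ of the curves, relabelled
$1,\dots,m$, such that
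\[
n\le n_j\le2n\quad\text{for some }n\ge K^{1+\eta/3-5\eps}\ge K .
\]
The bound \eqref{bv} remains true for this subfamily.

For a long edge $e$, let $\cJ_e$ be the set of $j$ such that $\gamma_j$ crosses $e$. Call
$e$ \emph{occupied} if $\cJ_e\ne\emptyset$, and let $\mathcal N$ be the number of occupied
edges. We show that
\begin{equation}\label{crowd}
\mathcal N\le K^{1/2+C\eps}\,n .
\end{equation}
On each occupied edge mark one crossing point. Fix a selected line, with marks
$x_1<\dots<x_k$. Let $T$ be the sum of the absolute increments of $H$ between consecutive
marks. Up to sign, these are increments of a single one of $U,V$, which we call $W$.

Let $N_\rho$ be the number of half-open dyadic intervals of length $\rho$ that contain a
mark. Take $r\le\rho$ and $\ell=K^\eps\rho\le R$. Cut the sequence of marks into blocks.
Start a new block on entering a new dyadic interval of length $\ell$, and also when $W$
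differs by more than $\rho^{1/2}$ from its value at the start of the block. There are at
most $N_\ell+T\rho^{-1/2}$ blocks. By (R2), each meets at most $CK^{2\eps^2+\eps/2}$ dyadic
intervals of length $\rho$. Thus
\[
\rho^{1/2}N_\rho\le CK^{2\eps^2}\big(\ell^{1/2}N_\ell+K^{\eps/2}T\big).
\]
Iterate this $1/\eps$ times, from $R$ down to $r$. Since $N_R\le3$ and $k\le3N_r$,
\begin{equation}\label{abp}
k\le K^{3\eps}\big(K^{1/2}+r^{-1/2}T\big).
\end{equation}

To bound $T$, let $\iota(z)$ be the number of sets $G_j$ that contain $z\in\cG$. The sets
are nested, so $\cJ_e=\{j:\min_e\iota<j\le\max_e\iota\}$. Between two consecutive occupied
edges $e,e'$ on a line, $\iota$ is constant. Hence $\cJ_e\cup\cJ_{e'}$ is an interval of
integers. By \eqref{level}, the increment of $H$ between their marks is at most
\[
2\zeta+\sum_{j\in\cJ_e\cup\cJ_{e'},\ j<m}|h_{j+1}-h_j| .
\]
By \eqref{bv}, the sum of $T$ over all selected lines is therefore at most
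$2\zeta\mathcal N+4nK^{C\eps}R^{1/2}$. Now sum \eqref{abp} over the at most $CK$ lines.
Since $r^{-1/2}\zeta=K^{-1/2}$, the term containing $\mathcal N$ is absorbed into the left
side. As $n\ge K$, we obtain \eqref{crowd}.

\medskip\noindent\emph{Step 6: the contradiction.}
If $j\in\cJ_e$, then $e$ contains a boundary edge of $E_{t_j}$, so
$\min_ew\le t_j<\max_ew$. Hence $\osc_ew\ge(|\cJ_e|-1)/(20K)$. By \eqref{crowd}, summing
over occupied edges,
\[
\sum_e(|\cJ_e|-1)\ge nm-\mathcal N\ge nm/2 .
\]
The Cauchy--Schwarz inequality now gives
\[
\sum_e(\osc_ew)^2\ge\frac{c\,(nm/K)^2}{\mathcal N}\ge K^{1/2+\eta/3-C\eps}.
\]
Each long edge lies in at most two adjacent dyadic squares of side $r$, and each square is
used a bounded number of times. So by \eqref{b} the left side is at most $CK^{1/2+2\eps}$.
This is a contradiction if $\eps$ is small compared with $\eta$ and $K$ is large.
\end{proof}

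\section{Superdiffusive bounds}\label{s:bounds}

Everything in this section is deterministic, and applies equally to the reversed
environment.

\subsection{The oscillation inequality}

For an interval $I$, let $u_I$ be the function $u$ truncated to $I$, and put
\[
\cE_Q(u;I)=2\sum_{z,z'\in Q}p(z,z')\int_{I\cap[u(z),u(z')]}|u(z')-t|\,dt .
\]
Here $[u(z),u(z')]$ is the interval between the two values. For $I=\RR$ this is the energy
$\cE_Q(u)=\sum p(z,z')(u(z')-u(z))^2$, and in general $\cE_Q(u;I)\ge\cE_Q(u_I)$. We omit
$Q$ when it is the whole lattice. Taylor's formula reads
\begin{equation}\label{tanaka}
L\Phi(u)(z)-\Phi'(u(z))Lu(z)
=\sum_{z'}p(z,z')\int_{[u(z),u(z')]}\Phi''(t)\,|u(z')-t|\,dt .
\end{equation}

Call $u$ \emph{$I$-harmonic} in a square $Q$ if two conditions hold. First, $Lu=0$ at each
interior vertex of $Q$ where $u$ lies in the interior of $I$. Second, on every lattice
subsquare $u_I$ attains its maximum and its minimum on the boundary. When $s>0$, double
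stochasticity gives every finite set a positive exit rate, so the usual maximum principle
holds. In particular, harmonic functions are $I$-harmonic.

\begin{proposition}[Oscillation inequality]\label{osc}
Let $S$ be a cell of side $R$ such that $S^*$ is $B$-good. If $u$ is $I$-harmonic in $S^*$,
then
\[
(\osc_Su_I)^2\le C_B\,R^{-1/2}\,\cE_{S^*}(u;I).
\]
\end{proposition}

\begin{proof}
We prove this with the constant $\Lambda=C_0B^{1000/\eps^2}$, by induction on $R$. Take the
least $K$ allowed in Proposition \ref{rig} with $K^{\eps^2}\ge B$. Joining two points by a
path gives the inequality with constant $CBR^2$. This settles the case $R<M^{10}$ if $C_0$
is large. So let $R\ge M^{10}$. The environment is then $R^\eps$-admissible in $S^*$.

Suppose that the inequality fails. Shrink $I$ to the range of $u_I$ on $S$, and normalize
so that $I=[0,1]$. Put $w=u_I$. Then
\[
\cE:=\cE_{S^*}(u;I)\le R^{1/2}/\Lambda .
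\]
We check (a)--(c) of Proposition \ref{rig}. Property (a) is the maximum principle.

By heredity and induction, the inequality holds with constant $\Lambda(R/\rho)^\eps$ for
the cells of side $\rho\le R/2$ in $S^+$. At each scale their triples have bounded overlap.
Hence $[w]^2_{S^+}\le C\Lambda\cE\le CR^{1/2}$, which gives (b).

For (c), let $j_t$ be the flow \eqref{current} of $\beta_t(w)=\beta_t(u)$. For
$e=\{z,z'\}$ put $\Delta_t(e)=2s(e)|\beta_t(w(z'))-\beta_t(w(z))|$. By \eqref{tanaka},
$\sum|\Div j_t|\le C\delta^{-2}\cE$. If $w\notin(t,t+\delta)$ at an endpoint of $e$, then
$\beta_t'(w)$ vanishes there, so $\Delta_t(e)\le C\delta^{-2}s(e)(w(z')-w(z))^2$. Thus
$\sum'\Delta_t\le C\delta^{-2}\cE$ as well. These bounds suffice because
$\Lambda\ge CM^7$. Finally, by \eqref{CS},
\[
\int\sum_e\Delta_t(e)\,dt\le CR^\eps\sum_{|S'|=1}\osc_{S'}w\le CR^{5/4+2\eps}\le R^{3/2}/M .
\]
This contradicts Proposition \ref{rig}.
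\end{proof}

\subsection{Exit times}

For the rest of this section, $z\in\ZZ^2$, $R\ge1$, and $Q(z,200R)$ is $B$-good. Let $\tau$
be the exit time from $D=Q(z,R)$, and let $G$ be the Green function of the walk killed at
time $\tau$. Let $\phi$ be the probability of hitting $Q(z,R/2)$ before $\tau$. On $D$, the
function $-L\phi$ is nonnegative and supported on the boundary of the lattice square
$Q(z,R/2)$. Its total mass on $D$ is the capacity, denoted by $\Capa$.

\begin{proposition}[Capacity and exit times]\label{exit}
We have
\[
\Capa\le C_BR^{1/2},\qquad\max_y\bE_y\tau\le C_BR^{3/2},\qquad\bE_z\tau\ge R^{3/2}/C_B .
\]
Moreover, for every integer $1\le n\le R/2$,
\begin{equation}\label{tail}
\bP_z\big(\tau\le R^{3/2}/(C_Bn)\big)\le\exp\big(-n^{1/2}/C_B\big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Capacity.} For bounded $R$ the claim follows from the bound on the rates. Otherwise
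take a smooth cutoff $\psi$ at scale $R$, equal to $1$ on $Q(z,R/2)$ and supported in $D$.
Then $\Capa=-\sum\psi L\phi$, and $\cE(\phi)=-2\sum\phi L\phi=2\Capa$. The function $\phi$
is $[0,1]$-harmonic in every square of side at most $R/2$. Proposition \ref{osc} gives
$[\phi]_Q\le C_B\Capa^{1/2}$ on a cell $Q\supset Q(z,2R)$ of side at most $16R$. By Lemma
\ref{flux}, $\Capa\le C_BR^{1/4}\Capa^{1/2}$.

\emph{Upper bound.} Let $g=G(\cdot,y)$. Sum \eqref{tanaka} over the lattice, with
$\Phi'(t)=t\wedge a$. This gives
\begin{equation}\label{genergy}
\cE(g;[0,a])\le2a .
\end{equation}
The function $g$ is $[0,a]$-harmonic in every square that does not contain $y$. For dyadic
$4\le\rho\le2R$, let $a=\max\{g(x):|x-y|_\infty\ge\rho\}$. Each annulus
$\rho'\le|x-y|_\infty\le2\rho'$ is covered by a bounded number of cells of side $\rho'/4$
whose triples avoid $y$. Since $g$ vanishes outside $D$, Proposition \ref{osc} gives
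\[
a\le\sum_{\rho'\ge\rho\text{ dyadic}}\big(C_B(R/\rho')^\eps\rho'^{-1/2}a\big)^{1/2}.
\]
Hence $a\le C_B(R/\rho)^\eps\rho^{-1/2}$. A path of bounded length from $y$, together with
\eqref{genergy} for $a=g(y)$, then gives $\max g=g(y)\le C_BR^\eps$. Apply these bounds in
the reversed environment and sum over $D$. We obtain $\sum_xG(y,x)\le C_BR^{3/2}$.

\emph{Lower bound.} If $R\le C_B$, the first holding time suffices. Otherwise let
$g=G(z,\cdot)$, which is a Green function of the reversed walk. Since
$1=\phi(z)=\sum_{y\in D}g(y)(-L\phi)(y)$, some point on the boundary of $Q(z,R/2)$ has
$g\ge a:=R^{-1/2}/C_B$. By the maximum principle, every smaller concentric square has such
a point on its boundary.

Consider a tiling by cells of side $\rho\le R/16$. At least $cR/\rho$ tiles contain such a
point at distance at least $R/4$ from $z$. By Proposition \ref{osc} and \eqref{genergy},
these tiles satisfy
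\[
\sum_S\big(\osc_S(g\wedge a)\big)^2\le C_B(R/\rho)^{1/2+\eps}a^2 .
\]
So, when $R/\rho$ is a large enough $C_B$, one of them has $g\ge a/2$ throughout. Then
$\bE_z\tau\ge\rho^2a/2\ge R^{3/2}/C_B$.

\emph{Tail bound.} The Markov property gives
$\bE_z\tau\le t+\bP_z(\tau>t)\max_y\bE_y\tau$. Hence
$\bP_z(\tau>R^{3/2}/C_B)\ge1/C_B$. To leave $D$, the walk must make at least $n$ successive
exits from squares of radius $\rho=R/(2n)$ centred at its current position. By heredity,
each takes time at least $q\rho^{3/2}$ with conditional probability at least $q$, where
$q=n^{-\eps}/C_B$. A binomial estimate gives
$\bP_z(\tau\le\frac12nq^2\rho^{3/2})\le e^{-nq/8}$, which implies \eqref{tail}.
\end{proof}

\subsection{The Harnack inequality}

\begin{proposition}[Harnack inequality]\label{harnack}
If $R\ge C_B$ and $u>0$ satisfies $Lu=0$ in $Q(z,8R)$, then
$\max_{Q(z,R)}u\le e^{C_B}\min_{Q(z,R)}u$.
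\end{proposition}

\begin{proof}
Normalize the minimum to $1$, and suppose that the maximum is at least $2^n$. For
$0\le j<n$ let $I_j=[2^j,2^{j+1}]$. Let $\Phi_j$ be the convex function with
$\Phi_j''=1_{I_j}$ that vanishes above $2^{j+1}$. Then $0\le\Phi_j\le2\cdot4^j$ on
$[0,\infty)$. Let $\phi^*$ be the probability that the reversed walk hits $Q(z,4R)$ before
leaving $Q(z,8R)$. The positive part of $L^*\phi^*$ has total mass equal to the capacity.
By \eqref{tanaka} and Proposition \ref{exit},
\[
\cE_{Q(z,4R)}(u;I_j)\le2\sum\phi^*L\Phi_j(u)=2\sum\Phi_j(u)L^*\phi^*\le C_B4^jR^{1/2}.
\]
Tile the plane by cells of side $\rho\le R/8$. By Proposition \ref{osc}, the tiles in
$Q(z,2R)$ satisfy
\[
\sum_{j<n}\sum_S4^{-j}(\osc_Su_{I_j})^2\le n\,C_B(R/\rho)^{1/2+\eps}.
\]
At least $cR/\rho$ disjoint rings of these tiles surround $Q(z,R)$, and each has at most
$CR/\rho$ tiles. By the maximum principle, the intervals $[\min_Su,\max_Su]$ along a ring
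cover $[1,2^n]$. All but $CR/\rho$ of the $I_j$ contain no endpoint of these intervals, and
so lie inside one of them. The left side is therefore at least $c(R/\rho)(n-CR/\rho)$.
Taking $R/\rho$ to be a large enough $C_B$ gives $n\le C_B$.
\end{proof}

We also need these estimates when $|Lu|\le m$. On a lattice square of side comparable to
$R$, write $u=u_0+u_1$, where $u_0$ is harmonic inside and $u_1$ vanishes on the boundary
and outside. Proposition \ref{exit} gives
\begin{equation}\label{replace}
|u_1|\le C_BR^{3/2}m,\qquad\cE(u_1)=-2\sum u_1Lu_1\le C_BR^{7/2}m^2 .
\end{equation}
Apply Propositions \ref{osc} and \ref{harnack} to $u_0$. For a cell $S\ni z$ of side $R$,
\begin{equation}\label{osc2}
(\osc_Su)^2\le C_B\big(R^{-1/2}\cE_{S^*}(u)+R^3m^2\big),
\end{equation}
and for $R\ge C_B$,
\begin{equation}\label{decay}
\osc_{Q(z,R)}u\le(1-e^{-C_B})\osc_{Q(z,16R)}u+C_BR^{3/2}m .
\end{equation}

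\section{Proof of Theorems \ref{main} and \ref{univ}}\label{s:proof}

Fix $H$ satisfying Lemma \ref{scales}(ii). A sequence of environments as in Theorem
\ref{univ} will be called \emph{admissible}. One example is the \emph{canonical} sequence
$h=N^{1/2}H(\cdot/N)$, $s=1+|dh|$, which is admissible for almost every $H$ by the Brownian
modulus of continuity. For any admissible sequence, a fixed $B$-regular square becomes
$B$-good when it is magnified by a large $N$.

\subsection{Limit points of the resolvent}

Fix $\alpha>0$ and $f\in C_c(\RR^2)$; constants may now depend on them. Kill the walk at
the boundary of $Q(0,N^2)$ and put
\[
u_N(z/N)=\bE_z\int_0^\infty e^{-\alpha t}f(X^N(t))\,dt .
\]
Then $u_N$ is uniformly bounded, and so is $N^{3/2}Lu_N=\alpha u_N-f$ inside the box.

\begin{proposition}[Limit points]\label{limit}
Every subsequence has a further subsequence along which $u_N$ converges locally uniformly
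to a continuous function $u$. There is a finite measure $\mu\ge0$ such that, for all $x$
and $R$, with $B=\sB(x,R)$:
\begin{enumerate}[(L1)]
\item $[u]^2_{Q(x,R)}\le C_B\big(\mu(Q(x,2R))+R^{7/2}\big)$;
\item $\osc_Qu\le\osc_{\partial Q}u+C_BR^{3/2}$ for every square $Q\subset Q(x,R)$;
\item $|u(x)|\le C\exp(-|x|^{1/4})$;
\item $\cL u=\alpha u-f$ and $\cL(u^2)=2u\,\cL u+\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{scales}(ii), every point of a compact set has at least $n/4$ scales $2^{-k}$
with $n/4\le k\le n$ and $\sB\le B_0$. Applying \eqref{decay} at these scales gives
asymptotic equicontinuity, hence the convergent subsequence. Define
\[
\mu_N=N^{-1/2}\sum_{z,z'}p(z,z')\big(u_N(z'/N)-u_N(z/N)\big)^2\,\delta_{z/N}.
\]
Its mass is $-2N^{-1/2}\sum u_NLu_N\le2N^{-2}\sum u_Nf\le C$. Let $\mu$ be a vague limit
along a further subsequence.

Cover a small square by lattice cells, apply \eqref{osc2}, and let $N\to\infty$. Summing
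over a dyadic subdivision and using heredity gives (L1). Property (L2) follows from
\eqref{replace} and the maximum principle. For (L3), apply \eqref{tail} to $Q(x,|x|/2)$
magnified by $N$, with $n=\lfloor|x|\rfloor$ and $B\le(\log|x|)^C$. It shows that, for
large $|x|$, the rescaled walk reaches the support of $f$ before time $|x|^{1/3}$ with
probability at most $\exp(-|x|^{1/3})$.

For (L4), let $\Phi_N$ be $u_N$ or $u_N^2$, with limit $\Phi$. It suffices to show that,
for every test function $\psi$,
\[
N^{-1/2}\sum_z\psi(z/N)L\Phi_N(z)\to\langle\cL\Phi,\psi\rangle .
\]
Sum by parts using \eqref{current}. By the Cauchy--Schwarz inequality and the energy bound,
the second term of the flow contributes $O(N^{-1/4+\kappa})$. In the first term, replace
$N^{-1/2}h(N\cdot)$ by the mollification of $H$ at scale $r$. The resulting sum converges
to the corresponding integral. By \eqref{osc2}, the seminorms $[\Phi_N]$ are locally
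bounded in the rescaled variables, uniformly in $N$. So Lemma \ref{young}(ii) and
\eqref{CS} bound the error of the replacement, for large $N$, by
\[
C\sum_{\rho\le C\text{ dyadic}}\min(\rho,r)^{1/2-\eps}\rho^{-1/4-\eps}\le Cr^{1/4-2\eps}.
\]
Let $r\to0$.
\end{proof}

Now let $g\in C_c(\RR^2)$, and let $u^*$ be a limit point of the resolvents of $g$ for the
\emph{reversed} walks of a second admissible sequence. It satisfies (L1)--(L3) with a
measure $\mu^*\ge0$, and
\[
\cL u^*=g-\alpha u^*,\qquad\cL(u^{*2})=2u^*\cL u^*-\mu^* .
\]
Our aim is to show that the distribution
\[
\nu=\cL(uu^*)-u\,\cL u^*-u^*\cL u
\]
vanishes. It does not change when constants are added to $u$ and $u^*$.

\subsection{The chain rule}

Our local estimates have constants that depend on $\sB$. The next lemma removes this
dependence.

\begin{lemma}[Localization]\label{loc}
Let $T$ be a distribution and $m$ a Radon measure. Suppose that for all small enough $R$,
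all $x$, and all $\psi$ adapted to $Q(x,R)$,
\[
|T(\psi)|\le C_{\sB(x,R)}\,m(Q(x,2R)).
\]
Then $T$ is a measure and $|T|\le Cm$, where $C$ depends only on the function
$B\mapsto C_B$.
\end{lemma}

\begin{proof}
Choose smooth functions $0\le\chi_k\le1$ with $|\nabla^i\chi_k|\le C2^{ik}$ for $i\le2$,
equal to $1$ on $\{x:\sB(x,2^{-k})\le B_0\}$ and supported within distance $2^{-k}$ of that
set. Fix a test function $\psi$ with $|\psi|\le1$, and a large $n$. Put
$\Pi_k=\prod_{n\le i<k}(1-\chi_i/n)$. Then, for $k'>n$,
\[
\psi=\sum_{n\le k<k'}n^{-1}\chi_k\Pi_k\psi+\Pi_{k'}\psi .
\]
By Lemma \ref{scales}(ii), on the support of $\psi$ we have
$|\nabla^i\Pi_k|\le C2^{ik}e^{-k/(2n)}$ for $i\le2$.

Split the $k$-th term by a partition of unity into pieces supported in squares
$Q(x,2^{-k-1})$. By heredity, $\sB(x,2^{-k-1})\le2B_0$ for every nonzero piece. So this
term contributes at most $Cn^{-1}e^{-k/(2n)}m(D_n)$ to $T(\psi)$, where $D_n$ is the
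$C2^{-n}$-neighbourhood of the support of $\psi$. In the same way, using
$\sB(x,2^{-k'})\le k'^C$, the last term contributes at most $Ck'^Ce^{-k'/(2n)}m(D_n)$. Let
$k'\to\infty$, sum over $k$, and let $n\to\infty$. We get
$|T(\psi)|\le Cm(\operatorname{supp}\psi)$, which implies the claim.
\end{proof}

\begin{proposition}[Chain rule with a defect]\label{chain}
The distribution $\nu$ is a measure, and there is $C$ such that
\begin{equation}\label{nu}
|\nu|\le C(b\mu+b^{-1}\mu^*)\qquad\text{for every }b>0 .
\end{equation}
For $w=u+au^*$ put $\mu_w=\mu+2a\nu-a^2\mu^*$. Then, for every smooth $\Phi$,
\begin{equation}\label{ito}
\cL\Phi(w)=\Phi'(w)\,\cL w+\tfrac12\Phi''(w)\,\mu_w .
\end{equation}
\end{proposition}

\begin{proof}
Let $\psi$ be adapted to $Q=Q(x,R)$, and put $Q'=Q(x,2R)$. Subtract from $u$ and $u^*$
their values at $x$. By \eqref{CS},
\[
[uu^*]_Q\le CR^{-1/4}[u]_Q[u^*]_Q .
\]
The functions $\cL u$ and $\cL u^*$ are bounded. So Lemma \ref{flux} and (L1) give
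\[
|\nu(\psi)|\le C_B\big(\mu(Q')+R^{7/2}\big)^{1/2}\big(\mu^*(Q')+R^{7/2}\big)^{1/2}.
\]
For small $R$, the term $R^{7/2}$ is an arbitrarily small multiple of the area of $Q'$.
Lemma \ref{loc} with $m=b\mu+b^{-1}\mu^*+b'\mathrm{Leb}$, followed by $b'\to0$, gives
\eqref{nu}.

Let $T$ be the difference of the two sides of \eqref{ito}. By the definition of $\mu_w$, it
vanishes when $\Phi$ is a quadratic polynomial. To estimate $T(\psi)$, we may therefore
subtract from $\Phi$ its second order Taylor polynomial at $w(x)$. With $\omega=\osc_Qw$,
we then have $|\Phi'(w)|\le C\omega^2$ and $|\Phi''(w)|\le C\omega$ on $Q$. Hence
\[
|T(\psi)|\le C_BR^{1/4}\omega^2[w]_Q+C\omega^2R^2+C\omega|\mu_w|(Q)
\le C_B\,\omega\,(\mu+\mu^*+\mathrm{Leb})(Q').
\]
Since $w$ is uniformly continuous, $\omega\to0$ uniformly as $R\to0$. Lemma \ref{loc} gives
$T=0$.
\end{proof}

\subsection{Singularity of the forward and backward energies}

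\begin{proposition}[Mutual singularity]\label{sing}
The measures $\mu$ and $\mu^*$ are mutually singular. Consequently $\nu=0$.
\end{proposition}

\begin{proof}
The second claim follows from the first by \eqref{nu}. Suppose that the first is false. By
the Besicovitch differentiation theorem, there are a point $x$ and numbers $c_1>0$,
$c_2\in\RR$ such that, as $R\to0$,
\begin{equation}\label{leb}
\big(|\mu^*-c_1\mu|+|\nu-c_2\mu|\big)(Q(x,R))=o\big(\mu(Q(x,R))\big),\qquad
\liminf R^{-2}\mu(Q(x,R))>0 .
\end{equation}

\emph{Choice of scale.} There are arbitrarily small dyadic $R$ with
\[
\sB(x,R)\le B_0,\qquad m_R:=\mu(Q(x,4R))\le2^{20}\mu(Q(x,R/4)).
\]
Indeed, otherwise Lemma \ref{scales}(ii) would give $n/8-O(1)$ disjoint ranges of scales
between $2^{-n-2}$ and $4$, across each of which the mass drops by a factor $2^{20}$. Then
$\mu(Q(x,2^{-n-2}))\le C2^{-5n/2}$, contrary to \eqref{leb}. From now on $R\to0$ along
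such scales, and constants do not depend on $R$.

Put $S=Q(x,R/2)$ and $\omega=R^{-1/4}m_R^{1/2}$. By \eqref{leb}, $R^{3/2}=o(\omega)$. By
(L1),
\[
[u]_{Q(x,2R)}+[u^*]_{Q(x,2R)}\le Cm_R^{1/2}.
\]
Test the identity $\mu=\cL((u-u(x))^2)-2(u-u(x))\cL u$ against a cutoff supported in $S$
and equal to $1$ on $Q(x,R/4)$. Lemma \ref{flux} gives
\[
2^{-20}m_R\le C\,(\osc_Su)\,R^{1/4}m_R^{1/2}.
\]
So $\osc_Su\ge c\,\omega$. By (L2), $\osc u\ge c\,\omega/2$ on the boundary of every
concentric square between $S$ and $S^+$.

\emph{Two combinations with negligible defect.} Since $c_1>0$, the equation
$1+2c_2a-c_1a^2=0$ has roots $a_-<0<a_+$. Put
\[
w_\pm=\frac4{c\,\omega}\,(u+a_\pm u^*).
\]
The function $4u/(c\omega)$ is a convex combination of $w_+$ and $w_-$. So on each of the
above boundaries, one of $w_\pm$ oscillates by at least $2$. Also
$[w_\pm]^2_{Q(x,2R)}\le CR^{1/2}$. Fix $K$ as in Proposition \ref{rig}, large in terms of
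this constant and $B_0$. By \eqref{leb}, $|\mu_{u+a_\pm u^*}|(S^*)=o(m_R)$. So \eqref{ito}
gives, uniformly in $t$,
\begin{equation}\label{small}
|\cL\beta_t(w_\pm)|(S^*)\le C\delta^{-1}R^2/\omega+C\delta^{-2}\omega^{-2}o(m_R)=o(R^{1/2}).
\end{equation}
Fix $R$ so small that this is at most $R^{1/2}/M$.

\emph{Discretization.} Translate and magnify the picture, with Brownian scaling of $H$, so
that $S$ becomes a cell. We still call its side $R$; now $R$ can be any large power of $2$.
Regularity is preserved. So are the bounds $[w_\pm]^2\le CR^{1/2}$ and
$|\cL\beta_t(w_\pm)|(S^*)\le R^{1/2}/M$. By uniform continuity, for large $R$ the functions
$w_\pm$ oscillate by less than $\delta/4$ on every square of side $4$. Hence the
restriction to $\ZZ^2$ of one of them, say $w$, has properties (a) and (b) of Proposition
\ref{rig}.

For (c), take a smooth even function $\chi\ge0$ of integral $1$, supported in
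$(-\frac14,\frac14)$, and put $\varphi=\chi*1_{[-1/2,1/2]}$. The integer translates of
$\varphi$ form a partition of unity. For $z=(z_1,z_2)$ define
\begin{align*}
j_t(z,z+e_1)&=\iint\beta_t(w)\,\chi(x-z_1-\tfrac12)\,\varphi(y-z_2)\,dx\,dU(y),\\
j_t(z,z+e_2)&=\iint\beta_t(w)\,\varphi(x-z_1)\,\chi(y-z_2-\tfrac12)\,dV(x)\,dy .
\end{align*}
Then $\Div j_t(z)=\langle\cL\beta_t(w),\varphi(x-z_1)\varphi(y-z_2)\rangle$. Therefore
$\sum|\Div j_t|\le R^{1/2}/M$.

With $\beta_t(w)$ replaced by $1$, the same formulas give $dh$ for
$h(x,y)=(U*\chi)(y)-(V*\chi)(x)$. By (R1), $|h-H|\le R^\eps$ for large $R$. Let
$\Delta_t(e)$ be the larger of the two errors $|j_t-\beta_t(w)\,dh|$ at the endpoints of
$e$. It vanishes if $w\notin(t,t+\delta)$ at an endpoint, because $\beta_t(w)$ is then
constant near $e$. Finally, apply Lemma \ref{young}(ii) on a square of side $4$ around each
edge, integrate in $t$, sum over the edges, and use \eqref{CS}:
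\[
\int\sum_e\Delta_t(e)\,dt\le C\sum_{\rho\le4\text{ dyadic}}\rho^{3/2}(R/\rho)^{5/4+2\eps}
\le CR^{5/4+2\eps}.
\]
For large $R$ this is at most $R^{3/2}/M$. So $w$ also has property (c), contradicting
Proposition \ref{rig}.
\end{proof}

\subsection{Conclusion}

\emph{Uniqueness.}
By Proposition \ref{sing}, $\cL(uu^*)=ug-u^*f$. Test this against a cutoff equal to $1$ on
$Q(0,R/2)$ and supported in $Q(0,R)$. The left side involves only the values of $uu^*$
outside $Q(0,R/4)$. Since $\sB(0,R)\le(\log R)^C$, Lemma \ref{flux}, (L1) and (L3) show
that it tends to $0$ as $R\to\infty$. Hence
\begin{equation}\label{dual}
\int ug=\int u^*f .
\end{equation}
For each $g$, fix one $u^*$ coming from the canonical sequence. Then \eqref{dual}
determines $u$. So $u_N$ converges locally uniformly along the whole sequence, and the
limit $\mathsf R_\alpha f$ is the same for all admissible sequences.

\begin{proof}[Proof of Theorem \ref{univ}]
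By \eqref{tail}, for each $r>0$ the probability that $X^N$ moves a distance $r$ in time $t$
tends to $0$ when $N\to\infty$ and then $t\to0$. This is uniform over starting points in a
compact set. Compact containment follows from \eqref{tail} and $\sB(0,2^n)\le n^C$. By
Aldous's criterion \cite{Al}, the laws of $X^N$ are tight. The jumps have size $1/N$, so
every limit is supported on continuous paths.

For $f_i\in C_c(\RR^2)$ and $\alpha_i>0$, the Markov property and the convergence of
resolvents give
\[
\bE_{z_N}\int_{\RR_+^k}\prod_{i=1}^ke^{-\alpha_it_i}f_i\big(X^N(t_1+\dots+t_i)\big)\,dt
\to\mathsf R_{\alpha_1}\big(f_1\mathsf R_{\alpha_2}(f_2\cdots\mathsf R_{\alpha_k}f_k)\big)(x).
\]
These Laplace transforms determine the limit law, which we call $\bP^H_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) The canonical sequence shows that $\bP_x^H$ is measurable in $H$. Convergence holds for
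every sequence $z_N/N\to x$. So $\bP_x^H$ is continuous in $x$, and the Markov property
passes to the limit. Together with path continuity, these give the strong Markov property.
Letting $g\uparrow1$ in \eqref{dual}, and using that the reversed limit is conservative, we
get $\alpha\int\mathsf R_\alpha f=\int f$. Thus Lebesgue measure is invariant.

Theorem \ref{univ} also shows that the family is covariant under translations. Since $N$
is real, it shows further that replacing $H$ by $a^{-1/2}H(a\,\cdot)$ replaces $Z(t)$ by
$a^{-1}Z(a^{3/2}t)$. This gives self-similarity. By the upper bound on exit times, $Z$ is
not constant. If $\bP_0^H$ did not depend on $H$, translation covariance would make $Z$ a
continuous L\'evy process. A nonconstant continuous L\'evy process cannot be self-similar
with index $2/3$.

(ii) For each $N$, use \eqref{cond} with $M=N^2$ to couple the environment with
$N^{1/2}H(\cdot/N)$, for one and the same $H$. By the Borel--Cantelli lemma, every sequence
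$N\to\infty$ has a subsequence along which the environments are almost surely admissible.
Theorem \ref{univ} then gives convergence in probability under these couplings, and hence
convergence in distribution.

(iii) Let $N$ and the integer $n$ be large. Apply \eqref{tail} with $R=nN$ and $B=n^c$,
for a small $c$. Then $R^{3/2}/(C_Bn)\ge N^{3/2}$. By Lemma \ref{scales}(i) and
\eqref{cond}, for every $q$,
\[
\bP\Big(\sup_{t\le1}|X^N(t)|_\infty>n\Big)\le C\exp(-n^{c'})+C_q(nN)^{-q}.
\]
So all powers of $|X^N(1)|$ are uniformly integrable, and their expectations converge by
(ii). Take $N=t^{2/3}$. The limit is positive because $Z$ is self-similar and not constant.
\end{proof}

\subsection{Bonus: an intrinsic description of the limit}

The proof of \eqref{dual} used only properties (L1)--(L4) of $u$. Therefore
$\mathsf R_\alpha f$ is the only continuous function that satisfies (L1)--(L4) with some
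finite measure $\mu\ge0$. This characterizes the limiting diffusion in terms of $H$,
without reference to a lattice.

\end{document}
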